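\documentclass{amsart}
\numberwithin{equation}{section}
\usepackage{amssymb}
\usepackage[colorlinks]{hyperref}

\newtheorem{thmm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}[lem]{Corollary}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{rem}[lem]{Remark}

\newcommand\cA{{\mathcal A}}
\newcommand\cC{{\mathcal C}}
\newcommand\cD{{\mathcal D}}
\newcommand\cN{{\mathcal N}}
\newcommand\cO{{\mathcal O}}
\newcommand\cX{{\mathcal X}}
\newcommand\cZ{{\mathcal Z}}
\newcommand\bB{{\mathbb B}}
\newcommand\bE{{\mathbb E}}
\newcommand\bP{{\mathbb P}}
\newcommand\bR{{\mathbb R}}
\newcommand\bT{{\mathbb T}}
\newcommand\bZ{{\mathbb Z}}
\newcommand\ve{\varepsilon}
\newcommand\sfc{{\mathsf c}}
\newcommand\sfj{{\mathsf j}}
\newcommand\sfm{{\mathsf m}}
\newcommand\sfH{{\mathsf H}}
\newcommand\ff{{\mathfrak f}}
\newcommand\fe{{\mathfrak e}}
\newcommand\Ent{\operatorname{Ent}}
\newcommand\Div{\operatorname{div}}
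\newcommand\sech{\operatorname{sech}}
\newcommand\av[1]{\langle\!\langle #1\rangle\!\rangle}
\newcommand\tn[1]{|\!|\!| #1|\!|\!|}

\begin{document}

\title[Euler equations for a Hamiltonian gas]{Euler equations for a Hamiltonian gas with chaotic internal degrees of freedom}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study a gas of interacting molecules at fixed density, in any dimension. Each molecule carries a geodesic flow on a hyperbolic surface, coupled with strength $\ve$ to its translational motion. The dynamics is autonomous, Hamiltonian and free of noise. We prove that in a box of side $L$ mass, momentum and energy follow the smooth solutions of the compressible Euler equations, with the non-ideal thermodynamic pressure, whenever $\ve\to0$ and $L\ve^2\to\infty$. In particular one may let $L\to\infty$ first. For $L\ve^2\to0$ local equilibrium does not propagate.
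\end{abstract}
\maketitle

\section{Introduction}
Deducing the equations of fluid motion from the mechanics of molecules is one of the oldest tasks of mathematical physics. For a fluid of fixed density the expected answer goes back to Morrey \cite{Mo}: after a hyperbolic rescaling, the conserved quantities should obey the compressible Euler equations, with the pressure given by equilibrium statistical mechanics (see \cite{Sp,PS} for reviews). The obstacle is to prove that the dynamics maintains local equilibrium.

Rigorous results have been reached by several routes. One can add a conservative noise. In this way Olla, Varadhan and Yau \cite{OVY} obtained the Euler equations for a gas with bounded velocities; see also \cite{FFL,LO,BO}. One can dilute the gas and pass through the Boltzmann equation, as Deng, Hani and Ma \cite{DHM} did for hard spheres, but then the limiting fluid is ideal. One can work in a mean field regime \cite{Oe}, or with solvable dynamics such as hard rods \cite{BDS} and disordered harmonic chains \cite{BHO}. For real fluids the recent account \cite{BGSS} records complete results only for stochastic dynamics. The closest deterministic result in spirit is \cite{CLO}, where the heat equation is derived for a harmonic chain driven by an external chaotic field whose speed grows like a power of the size of the system.

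Our starting point is an idea of Dolgopyat and Liverani \cite{DL}. They showed that geodesic flows in negative curvature, placed on finitely many sites and coupled with strength $\ve$, produce a conservative noise on times of order $\ve^{-2}$. They identified this noise from the invariance of the Gibbs measures and time reversal, and they kept the hyperbolicity uniform by making the kinetic energy homogeneous of degree one, and the coupling small, at low energies. We place such a flow inside each molecule of a gas and let it do the work of the noise in \cite{OVY}. The outcome is a derivation of the Euler equations of a real fluid, in three dimensions as in any other, from a closed Hamiltonian system. To our knowledge it is the first one at fixed density and fixed interaction range.

The limit theorem of \cite{DL}, which rests on \cite{Do}, cannot be applied here. The number of molecules may be arbitrarily large compared with $\ve^{-1}$, the times are much longer than $\ve^{-2}$, and the uncoupled gas has a dynamics of its own about which nothing is known. We therefore do not approximate the motion by a diffusion. We prove instead that time averages satisfy an integration by parts formula along both the unstable and the stable directions, uniformly in the volume. Comparing the two formulae at first order in $\ve$ gives an identity that forces the local statistics to be Gibbsian. Yau's relative entropy method \cite{Ya} then applies.

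The paper is organized as follows. Section \ref{sec:model} presents the model and the theorem, and Section \ref{sec:heu} explains the mechanism informally. Section \ref{sec:entropy} collects the entropy estimates. The dynamical part of the argument occupies Sections \ref{sec:averaging} and \ref{sec:first}. In Section \ref{sec:structure} we identify the local statistics, in Section \ref{sec:currents} we close the conservation laws, and in Section \ref{sec:weak} we treat couplings that are too weak. The two appendices contain the equilibrium facts that we need and the computation of a correlation function.

\section{The model and the result}\label{sec:model}
Let $M$ be a closed connected oriented surface of curvature $-1$. Let $\Sigma=T^1M$, with normalized Liouville measure $d\xi$, and let $g^t$ be the geodesic flow, with generator $X$. There are horocycle vector fields $U^\pm$ on $\Sigma$, preserving $d\xi$, such that
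\begin{equation}\label{eq:sl2}
[X,U^\pm]=\mp U^\pm,\qquad [U^+,U^-]=X.
\end{equation}
Thus $dg^t\,U^\pm=e^{\pm t}U^\pm\circ g^t$.

Fix $d\ge1$ and set $\bT_L=(\bR/L\bZ)^d$, $\bT=\bT_1$. A molecule has a position $q\in\bT_L$, a momentum $p\in\bR^d$ and an internal state, which is a nonzero covector on $M$. We describe the latter by its direction $\xi\in\Sigma$ and its energy $E>0$, equal to $\Lambda$ times its length. Here $\Lambda$ is a fixed speed. Up to a constant, the Liouville measure of $x=(q,p,E,\xi)$ is $dx=dq\,dp\,E\,dE\,d\xi$. The phase space is the disjoint union over $N$ of the $N$-molecule spaces, with the measure $d\omega=dx_1\cdots dx_N/N!$.

As in \cite{OVY}, the velocities are bounded: the kinetic energy is $\kappa(p)=\sqrt{1+|p|^2}$, and we put $v=\nabla\kappa$. The interaction is a smooth version of the Widom--Rowlinson fluid \cite{WR}. Let $J>0$ and let $\chi:\bR^d\to(0,\infty)$ satisfy\footnote{An example is $\chi(y)=\exp(-\sqrt{1+|y|^2})$. The second condition implies that $\chi$ extends holomorphically to a strip, with $|\chi(y+z)|\le C\chi(y)$ for small complex $z$.}
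\[
\chi(y)\le Ce^{-|y|/C},\qquad |\partial^m\chi|\le C^{|m|}m!\,\chi\quad\text{for all multi-indices }m .
\]
Summing over all periodic images of the molecules, we set
\[
\rho(y)=\sum_i\chi(y-q_i),\qquad \Phi(q_1,\dots,q_N)=J\int_{\bT_L}\big(1-e^{-\rho(y)}\big)\,dy .
\]
Write $\partial_i=\partial_{q_i}$. Since $\rho^ke^{-\rho}$ is bounded for every $k$, we have, uniformly in $N$, $L$ and $i$,
\begin{equation}\label{eq:bounded}
\sum_{j_1,\dots,j_m}|\partial_i\partial_{j_1}\cdots\partial_{j_m}\Phi|\le C_m\qquad(m\ge0).
\end{equation}

To couple the internal and the translational motion, choose real, orthonormal, nonconstant eigenfunctions $V_1,\dots,V_d$ of the Laplacian of $M$, regarded as functions on $\Sigma$. Choose $K:\bR^d\to\bR^d$ smooth, bounded with all its derivatives, and with $\det\nabla K\ne0$ almost everywhere.\footnote{The choice $K_r=v_r^2$ makes the dynamics time reversible.} With $\phi(E)=E/(1+E)$, the Hamiltonian is
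\begin{equation}\label{eq:H}
H_\ve=\sum_i\big[\kappa(p_i)+E_i+\ve W(x_i)\big]+\Phi,\qquad W=\phi(E)\,V(\xi)\cdot K(p).
\end{equation}
Its flow $F^t$ is generated by $\cX=\cX_0+\ve\cX_1$, where
\[
\cX_0=\cA+\Lambda\sum_iX_i,\qquad \cA=\sum_i\big(v(p_i)\cdot\partial_i-\partial_i\Phi\cdot\partial_{p_i}\big),\qquad \cX_1=\sum_i\cX_{1,i},
\]
and $\cX_{1,i}$ is the following vector field, acting on the $i$th molecule:
\begin{equation}\label{eq:X1}
\nabla_pW\cdot\partial_q+\Lambda\Big[(\partial_EW)X-(XW)\partial_E+\frac{(U^-W)U^+-(U^+W)U^-}{E}\Big].
\end{equation}
The flow is complete and preserves $d\omega$, the number of molecules, the total momentum and $H_\ve$. We call $S^t$ the flow of $\cA$. By \eqref{eq:bounded}, the $\ell^1$ and $\ell^\infty$ operator norms of the Jacobian matrix of $\cA$ are bounded by a constant $\Lambda_0$ independent of $N$, $L$ and $\Lambda$. Throughout we assume $\Lambda>\Lambda_0$.

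We turn to the thermodynamics, which is that of $\ve=0$. Let $\cD$ be the convex set of parameters $\lambda=(\lambda_0,\beta u,-\beta)\in\bR^{d+2}$ with $\beta>0$ and $|u|<1$. For a configuration in a bounded set $\Delta\subset\bR^d$ put
\[
\Phi_\Delta=J\int_\Delta\Big(1-e^{-\sum_{q_i\in\Delta}\chi(y-q_i)}\Big)dy,\qquad
\eta_\Delta=\sum_{q_i\in\Delta}\big(1,p_i,\kappa(p_i)+E_i\big)+(0,0,\Phi_\Delta),
\]
and $\cZ_\Delta(\lambda)=\int e^{\lambda\cdot\eta_\Delta}d\omega$. The limit $\Theta(\lambda)=\lim|\Delta|^{-1}\log\cZ_\Delta(\lambda)$ along cubes exists and is convex. The \emph{one-phase region} $\cO$ is the largest open set on which $\Theta$ is smooth with positive definite Hessian. For any given $\beta,u$ it contains all sufficiently low densities (Lemma \ref{lem:thermo}). On $\cO$ the densities of mass, momentum and energy are $w=(n,\varpi,e)=\nabla\Theta(\lambda)$, with $n>0$, and the pressure is $P=\Theta/\beta$. The Euler equations read
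\begin{equation}\label{eq:euler}
\partial_tw+\sum_{k=1}^d\partial_k\ff_k(w)=0,\qquad \ff_k=u_kw+P\,(0,\mathbf e_k,u_k)=\nabla_\lambda(u_k\Theta),
\end{equation}
where $\mathbf e_k$ is the $k$th coordinate vector. In the unknown $\lambda$ this system is symmetric hyperbolic, so smooth data in $\cO$ give smooth solutions for some positive time \cite{Ka}.

The microscopic counterpart of $w$ is the measure
\[
\eta=\sum_i\big(1,p_i,\kappa(p_i)+E_i\big)\delta_{q_i}+\big(0,0,J(1-e^{-\rho(y)})\big)dy .
\]
For $f:\bT\to\bR^{d+2}$ write $\langle f,\eta\rangle=L^{-d}\int f(y/L)\cdot\eta(dy)$. Let $\bP$ be a law with finite mean energy and finite $\Ent(\bP)=\int\log(d\bP/d\omega)\,d\bP$. For a smooth profile $\lambda:\bT\to\cO$ define
\[
\sfH_L(\bP,\lambda)=L^{-d}\Ent(\bP)-\bE\langle\lambda,\eta\rangle+\int_\bT\Theta(\lambda(y))\,dy .
\]
Up to an error $o(1)$, this is the relative entropy per unit volume of $\bP$ with respect to the \emph{local Gibbs state}, the law with density proportional to $\exp(L^d\langle\lambda,\eta\rangle)$; see Lemma \ref{lem:localGibbs}. We write $\bP_t$ for the image of the initial law under $F^t$.

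\begin{thmm}\label{thm:main}
Let $\lambda\in\cC^2([0,t_*]\times\bT,\cO)$ be such that $w=\nabla\Theta(\lambda)$ solves \eqref{eq:euler}, and put $h_L(t)=\sfH_L(\bP_{Lt},\lambda(t,\cdot))$. Consider any sequence of sizes $L\to\infty$, couplings $\ve\to0$ and initial laws with $h_L(0)\to0$, for instance the local Gibbs states.
\begin{enumerate}
\item[(a)] If $L\ve^2\to\infty$, then $\sup_{t\le t_*}|h_L(t)|\to0$ and, for every continuous $f$,
\[
\sup_{t\le t_*}\bE\,\Big|\langle f,\eta\rangle\circ F^{Lt}-\int_\bT f(y)\cdot w(t,y)\,dy\Big|\longrightarrow0 .
\]
\item[(b)] If $L\ve^2\to0$, and the temperature is uniform at time $0$ but not at time $t_*$, then $\liminf h_L(t_*)>0$.
\end{enumerate}
\end{thmm}

\begin{rem}
The sequence is arbitrary, so (a) is a uniform statement. For local Gibbs data and every $\delta>0$ there are $\ve_\delta,A_\delta>0$ such that $\sup_t|h_L(t)|\le\delta$ whenever $A_\delta L^{-1/2}\le\ve\le\ve_\delta$. Hence one fixed Hamiltonian, with small $\ve$, follows the Euler equations to a prescribed accuracy in all large volumes.
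\end{rem}

\begin{rem}
The potential $\Phi$, the density and the speed $\Lambda$ are not rescaled. The fluid is not ideal: two isolated molecules at relative position $q$ have the interaction energy $-J\int(1-e^{-\chi(y)})(1-e^{-\chi(y-q)})dy<0$, so the second virial coefficient does not vanish. The internal degrees of freedom thermalize and contribute to the heat capacity.
\end{rem}

\begin{rem}
We do not obtain the exact limit at fixed $\ve$, and we say nothing about the gas with $\ve=0$. The restrictions to smooth solutions, to the one-phase region and to bounded velocities are those of \cite{OVY}. In addition we need \eqref{eq:bounded}, which a pair potential violates in very crowded configurations. This is the reason for choosing a saturating interaction.
\end{rem}

Before entering the details, we indicate how the parts of the argument combine.

\begin{proof}[{\bf Proof of Theorem \ref{thm:main}}]
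The local Gibbs states are admissible data by Lemma \ref{lem:localGibbs}. Assume $L\ve^2\to\infty$. It suffices to prove (a) along a subsequence of any given subsequence. By Lemma \ref{lem:compact} we may assume that the law of the configuration, seen from a random point of space-time, has a limit $\mu$. Proposition \ref{prop:identity} provides an integration by parts formula for $\mu$, and Proposition \ref{prop:gibbs} deduces that $\mu$ is a mixture of Gibbs states and the vacuum. This allows us to replace the microscopic currents by the fluxes $\ff_k$ (Lemma \ref{lem:oneblock}). Then Proposition \ref{prop:gronwall} gives $\limsup\sup_th_L(t)\le0$, and Corollary \ref{cor:fields} gives the remaining assertions of (a). Part (b) is proved in Section \ref{sec:weak}.
\end{proof}

\section{Heuristic}\label{sec:heu}
This section is only a guide and is not used in the proofs.

The relative entropy of the initial law with respect to equilibrium is of order one per molecule, and it is conserved. Suppose that the distribution of an internal variable is not uniform along the unstable direction. The flow stretches this structure, so it must have been present at finer and finer scales in the past, and each scale costs entropy. Over a time $L$ the average cost per unit time is at most $O(1/L)$, so the average departure from uniformity is $O(L^{-1/2})$. The same reasoning, run backward, applies to the stable direction. The true unstable and stable directions differ from $U^\pm$ by $O(\ve)$, so they can be resolved from $U^\pm$ exactly when $L^{-1/2}\ll\ve$.

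Now take a function $a(\xi)$ of zero mean and an observable $\psi$ of the other variables. The time average of $a\psi$ is of order $\ve$, and linear response (compare \cite{Ru}) computes it in two ways. Uniformity along the unstable direction expresses it as an integral over the past. Uniformity along the stable direction expresses it as minus the same integral over the future. Hence the integral over the whole time axis vanishes, a constraint of the type familiar from Hopf's argument. After a deconvolution in time it says that the averaged state is invariant under
\begin{equation}\label{eq:Z}
Z_i=\partial_i-\partial_i\Phi\;D_i,\qquad D=\partial_E+E^{-1},
\end{equation}
the term $E^{-1}$ being due to the weight $E\,dE$. In words, a molecule can be displaced while its internal energy pays for the change in potential energy.

Displacing two molecules in the two possible orders transfers energy between them. This produces a common temperature and Gibbsian positions. Stationarity under $\cA$ then leaves only Maxwellian momenta.

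\section{Entropy estimates}\label{sec:entropy}
From now on $C$ denotes constants independent of $N,L,\ve$ and of time. We assume that $\ve$ is small and that $h_L(0)\le1$. We abbreviate $\kappa_i=\kappa(p_i)\ge1$ and $v_i=v(p_i)$. We use repeatedly the Gibbs inequality
\begin{equation}\label{eq:gibbs}
\Ent(\bP)\ge\bE\,\Xi-\log\int e^\Xi d\omega
\end{equation}
and its version for the relative entropy $\Ent(\cdot\,|\,\cdot)$. Let $\sfm$ be the invariant probability measure proportional to $e^{-H_\ve}d\omega$, and $\Pi$ the Poisson law with intensity $e^{-\kappa-E}dx$.

\begin{lem}\label{lem:apriori}
For all $t$,
\begin{equation}\label{eq:apriori}
\bE_t\sum_i(\kappa_i+E_i)+\Ent(\bP_t|\sfm)+\Ent(\bP_t|\Pi)\le CL^d .
\end{equation}
\end{lem}
\begin{proof}
The range of $\lambda$ is compact in $\cD$, so $\lambda\cdot(1,p,\kappa+E)+2c(\kappa+E)\le C$ for some $c>0$. Apply \eqref{eq:gibbs} with $\Xi=\sum_i[\lambda(0,q_i/L)\cdot(1,p_i,\kappa_i+E_i)+c(\kappa_i+E_i)]$. This gives $h_L(0)\ge cL^{-d}\bE\sum_i(\kappa_i+E_i)-C$. Hence the mean energy, and then $\Ent(\bP_0)$, are at most $CL^d$. The claim follows because $\Ent$, $N$ and $H_\ve$ are conserved, $W$ is bounded and $0\le\Phi\le JL^d$.
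\end{proof}

For $y\in\bT_L$ and $\Delta=y+[0,\ell)^d$ put $\bar\eta(y)=\ell^{-d}\eta_\Delta$. We have
\begin{equation}\label{eq:boundary}
0\le J\int_\Delta(1-e^{-\rho})-\Phi_\Delta\le J\sum_{q_i\notin\Delta}\int_\Delta\chi(y'-q_i)\,dy' .
\end{equation}
Since $\int_\Delta\int_{\Delta^c}\chi(y'-q)\,dq\,dy'\le C\ell^{d-1}$, under the energy bound in \eqref{eq:apriori} it follows that
\begin{equation}\label{eq:replace}
\bE\Big|\langle f,\eta\rangle-L^{-d}\int f(y/L)\cdot\bar\eta(y)\,dy\Big|\le C\|f\|_{\cC^1}\big(\ell/L+1/\ell\big).
\end{equation}
Let $\varrho(z)=\min(|z|,|z|^2)$ for $z\in\bR^{d+2}$.

\begin{lem}\label{lem:control}
There is $c>0$ with the following property. Given $\delta>0$, if $\ell$ is large enough and then $L$ is large enough, every law $\bP$ satisfying the energy bound in \eqref{eq:apriori} obeys, for all $t\le t_*$,
\[
c\,\bE\,L^{-d}\int\varrho\big(\bar\eta(y)-w(t,y/L)\big)\,dy\le\sfH_L(\bP,\lambda(t,\cdot))+\delta .
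\]
\end{lem}
\begin{proof}
Choose $C_0$ and $0<\delta_0\le1/(4C_0)$ so that $\Theta(\lambda+\zeta)\le\Theta(\lambda)+\zeta\cdot w+C_0|\zeta|^2$ for $|\zeta|\le\delta_0$ and $\lambda$ in the range of the solution. If $\cN$ is a fine enough finite net in the ball $|\zeta|\le\delta_0$, then
\[
\varrho_\cN(z):=\max_{\zeta\in\cN}\big(\zeta\cdot z-C_0|\zeta|^2\big)\ge\tfrac12\delta_0\,\varrho(z)-\delta/4 .
\]
To see this, take $\zeta$ near $\delta_0z/\max(1,|z|)$.

Pack $\lfloor L/\ell\rfloor^d$ cubes of side $\ell$, with corners $y_m$, into the torus. Let $\lambda_m,w_m$ be the values of $\lambda,w$ at $(t,y_m/L)$. Apply \eqref{eq:gibbs} with
\[
\Xi=\ell^d\sum_m\big[\lambda_m\cdot\bar\eta(y_m)-\Theta(\lambda_m)+\varrho_\cN(\bar\eta(y_m)-w_m)\big]-{\sum_i}'(\kappa_i+E_i),
\]
where the last sum is over the molecules outside the cubes. The integral of $e^\Xi$ factorizes. The uncovered region contributes $\exp(C\ell L^{d-1})$. A cube $\Delta$ contributes at most
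\[
\sum_{\zeta\in\cN}\cZ_\Delta(\lambda_m+\zeta)\,e^{-\ell^d\Theta(\lambda_m+\zeta)}\le e^{\delta\ell^d/4}
\]
for large $\ell$, because convex functions that converge pointwise converge locally uniformly. Average the resulting inequality over all translates of the packing and use \eqref{eq:replace}.
\end{proof}

\begin{cor}\label{cor:fields}
We have $\liminf\inf_th_L(t)\ge0$. If $\limsup h_L(t)\le0$, then $\langle f,\eta\rangle\circ F^{Lt}\to\int f\cdot w(t,\cdot)$ in $L^1$ for every continuous $f$. The convergence is uniform in $t$ if the hypothesis is.
\end{cor}
\begin{proof}
Combine Lemma \ref{lem:control} with \eqref{eq:replace} and $|z|\le\varrho(z)+\sqrt{\varrho(z)}$. By \eqref{eq:apriori} it is enough to treat smooth $f$.
\end{proof}

\begin{lem}\label{lem:localGibbs}
Let $\bP^*$ be the local Gibbs state of the profile $\lambda=\lambda(t,\cdot)$. Then $\sfH_L(\bP^*,\lambda)\to0$, and $\sfH_L(\bP,\lambda)=\sfH_L(\bP^*,\lambda)+L^{-d}\Ent(\bP|\bP^*)$ for every $\bP$.
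\end{lem}
\begin{proof}
The identity is immediate, and it shows that $\bP^*$ minimizes $\sfH_L$. As a trial state, fill the cubes of the above packing independently with the laws $e^{\lambda_m\cdot\eta_\Delta}d\omega/\cZ_\Delta$, and leave the rest empty. This state has bounded intensity, and $\log\cZ_\Delta\ge\ell^d\Theta$ (Appendix \ref{app:thermo}). So \eqref{eq:boundary} gives $\sfH_L\le C(\ell/L+1/\ell)$. The lower bound follows from Lemmas \ref{lem:apriori} and \ref{lem:control}.
\end{proof}

\section{Averaging the internal motion}\label{sec:averaging}
On the $N$-molecule space we use the frame $\{e_\alpha\}$ made of the fields $U^+$, $U^-$, $X$, $E\partial_E$, $\partial_q$, $\partial_p$ of all the molecules. For a tangent vector $b$, let $|b|_\infty$ be the largest modulus of its components. The components of $\cX$ are bounded. Those of $\cX_{1,i}$ depend on $x_i$ only and are bounded together with all their frame derivatives, by the choice of $\phi$.

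A \emph{test family} $\Psi$ assigns to each $N$ and $i\le N$ a $\cC^1$ function $\Psi_i$ on the $N$-molecule space. Its norm $\|\Psi\|$ is the supremum of $|\Psi_i|+|d\Psi_i(b)|$ over $N$, $i$, the phase point and $|b|_\infty\le1$. We write
\[
\av{\Psi_i}=\frac1{Lt_*}\int_0^{Lt_*}\bE_t\Big[L^{-d}\sum_i\Psi_i\Big]dt .
\]
Integrating a time derivative and using \eqref{eq:apriori}, we get
\begin{equation}\label{eq:stationary}
|\av{\cX\Psi_i}|\le C\|\Psi\|/L .
\end{equation}
For a smooth function $f$ on $\Sigma$ put $\|f\|_\pm=\|f\|_\infty+\|Xf\|_\infty+\|U^\mp f\|_\infty$. The derivative $U^\pm f$ does not enter this norm, and this will be essential.

\begin{prop}\label{prop:key}
If $\Psi_i$ does not depend on $\xi_i$ for any $i$, then
\[
|\av{(U^\pm f)(\xi_i)\,\Psi_i}|\le C\|\Psi\|\big(\ve\|f\|_\pm+L^{-1/2}\|f\|_{\cC^2}\big).
\]
\end{prop}

The proof uses the image of the span of the $U_i^+$ under the flow. The next lemma gives the usual cone and distortion estimates, in norms that do not deteriorate with $N$. For a matrix, $\|\cdot\|$ denotes the larger of its $\ell^1$ and $\ell^\infty$ operator norms.

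\begin{lem}\label{lem:frame}
For $t\ge0$ there are smooth vector fields $Y_i=U^+_i+\sum_\alpha G_{\alpha i}(t,\omega)e_\alpha$, where $e_\alpha$ runs over the fields that are not of type $U^+$, such that
\begin{enumerate}
\item[(i)] $\|G\|\le C\ve$;
\item[(ii)] $|dF^{-s}\sum_ib_iY_i|_\infty\le Ce^{-\Lambda s/2}\max_i|b_i|$ for $0\le s\le t$;
\item[(iii)] $\sum_i|\Div_\sfm Y_i|\le C\ve N$.
\end{enumerate}
\end{lem}
\begin{proof}
Define the matrix $A$ by $[\cX,e_\beta]=-\sum_\alpha A_{\alpha\beta}e_\alpha$. The components of a vector transported by the flow satisfy $\dot b=Ab$. Separating the $U^+$ components from the others,
\[
A=\begin{pmatrix}\Lambda+\ve A_1&\ve A_2\\ \ve A_3&A_0+\ve A_4\end{pmatrix},\qquad\|A_1\|,\dots,\|A_4\|\le C .
\]
The block $A_0$ equals $-\Lambda$ on the $U^-_i$, zero on the $X_i$ and $E_i\partial_{E_i}$, and the Jacobian of $\cA$ on the remaining directions. Hence $\|1+\delta A_0\|\le1+\delta\Lambda_0$ for small $\delta>0$.

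Let $\mathrm D_t=\partial_t+\cX$ be the derivative along trajectories. Define $G$ by
\begin{equation}\label{eq:riccati}
\mathrm D_tG=\ve A_3+(A_0+\ve A_4)G-GB,\qquad B=\Lambda+\ve A_1+\ve A_2G,\qquad G|_{t=0}=0 .
\end{equation}
In the sense of upper right derivatives,
\[
\mathrm D_t\|G\|\le-(\Lambda-\Lambda_0)\|G\|+C\ve(1+\|G\|)^2 .
\]
This gives global existence, (i), and $\|B-\Lambda\|\le C\ve$. Equation \eqref{eq:riccati} is equivalent to
\begin{equation}\label{eq:transport}
[\mathrm D_t,Y_i]=-\sum_jB_{ji}Y_j .
\end{equation}
Thus the span of the $Y_i$ is transported by the flow, and the coefficients of a transported vector solve $\dot b=Bb$. This proves (ii).

For a matrix valued function $Q$ let $\tn Q$ be the sum over $k$ of the moduli of all entries of $Y_kQ$. Then $\tn{QQ'}\le\tn Q\|Q'\|+\|Q\|\tn{Q'}$. By \eqref{eq:bounded} and (i), $\tn{A_m}\le CN$ for $0\le m\le4$. From \eqref{eq:transport},
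\[
\mathrm D_tY_kG=Y_k\mathrm D_tG-\sum_jB_{jk}Y_jG .
\]
Inserting \eqref{eq:riccati}, we obtain $\mathrm D_t\tn G\le-(2\Lambda-\Lambda_0-C\ve)\tn G+C\ve N$. Therefore $\tn G+\tn B\le C\ve N$.

Finally let $\mathfrak d_i=\Div_\sfm Y_i$. Since $\Div_\sfm\cX=0$, the divergence of \eqref{eq:transport} is
\[
\mathrm D_t\mathfrak d_i=-\sum_jB_{ji}\mathfrak d_j-\sum_jY_jB_{ji} .
\]
Hence $\mathrm D_t\sum_i|\mathfrak d_i|\le-(\Lambda-C\ve)\sum_i|\mathfrak d_i|+\tn B$. At $t=0$ we have $\mathfrak d_i=-\ve(U^+W)(x_i)$, and (iii) follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:key}]
We treat the sign $+$, and normalize $\|\Psi\|=\|f\|_{\cC^2}=1$. Fix $N$, and let $\sfm_N$ be $\sfm$ conditioned on $N$. Put
\[
\Xi=\sum_i(U^+f)(\xi_i)\Psi_i,\qquad\Xi_t=\int_0^t\Xi\circ F^{-s}ds,\qquad Y=\sum_if(\xi_i)\Psi_iY_i,
\]
with the $Y_i$ taken at time $t$. Since $Y_i-U_i^+$ has no $U^+$ component, (i) and (iii) give
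\[
|\Div_\sfm Y-\Xi|\le C\ve N\|f\|_+ .
\]
Moreover $|d\Xi(b)|\le CN|b|_\infty$, so (ii) gives $|Y\Xi_t|\le CN$, uniformly in $t$.

By invariance, $I(t):=\sfm_N(e^{\theta\Xi_t})$ equals $\sfm_N(\exp\theta\int_0^t\Xi\circ F^sds)$, and $I'(t)=\theta\,\sfm_N(\Xi e^{\theta\Xi_t})$. We replace $\Xi$ by $\Div_\sfm Y$ and integrate by parts:\footnote{There is no boundary term. The metric for which $\{e_\alpha\}$ is orthonormal is complete, the measure is finite, and the field $e^{\theta\Xi_t}Y$ and its divergence are bounded.}
\[
I'(t)\le-\theta^2\,\sfm_N\big((Y\Xi_t)e^{\theta\Xi_t}\big)+C|\theta|\ve N\|f\|_+I(t)\le CN\big(\theta^2+|\theta|\ve\|f\|_+\big)I(t).
\]
Integrating in $t$ and averaging over $N$, we find
\[
\sfm\Big(\exp\Big[\theta\int_0^t\Xi\circ F^sds-CNt\big(\theta^2+|\theta|\ve\|f\|_+\big)\Big]\Big)\le1 .
\]
The entropy inequality and \eqref{eq:apriori}, with $t=Lt_*$, now yield
\[
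\theta\av{(U^+f)(\xi_i)\Psi_i}\le C\big(L^{-1}+\theta^2+|\theta|\ve\|f\|_+\big).
\]
Choose $\theta=\pm L^{-1/2}$.

For the other sign, apply the same argument to the field $-\cX$ and the initial law $\bP_{Lt_*}$. This exchanges the roles of $U^+$ and $U^-$, and \eqref{eq:apriori} still holds.
\end{proof}

\begin{cor}\label{cor:haar}
For $\Psi$ as above and every smooth $f$ with $\int f\,d\xi=0$,
\[
|\av{f(\xi_i)\Psi_i}|\le C_f\|\Psi\|\big(\ve+L^{-1/2}\big).
\]
\end{cor}
\begin{proof}
Solve the elliptic equation $(X^2+(U^+)^2+(U^-)^2)f_0=f$ on $\Sigma$. Since $X=[U^+,U^-]$, we get $f=U^+f^++U^-f^-$ with smooth $f^\pm$.
\end{proof}

\section{Computing the first order correction}\label{sec:first}
Until the end of Section \ref{sec:currents} we assume $L\ve^2\to\infty$. Call a family $\psi_i=\phi(E_i)\tilde\psi_i$ \emph{admissible} if it does not depend on any $\xi_j$, and if $\tilde\psi_i$ and its first two differentials in the coordinates $(q,p,\log E)$ are bounded. The differentials are measured as multilinear forms for $|\cdot|_\infty$, and the bounds are uniform in $N,L,i$. We write $\psi_{i,s}=\psi_i\circ S^s$, and likewise $\tilde\psi_{i,s}$. By \eqref{eq:bounded} these families are admissible as well, locally uniformly in $s$, and
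\begin{equation}\label{eq:growth}
\|\tilde\psi\circ S^s\|\le Ce^{\Lambda_0|s|}.
\end{equation}

We need a function on $\Sigma$ that is a derivative along both horocycle fields. The next lemma is proved in Appendix \ref{app:kernel}.

\begin{lem}\label{lem:kernel}
Let $1\le r\le d$. There are smooth functions $a,a^\pm$ on $\Sigma$ and a smooth even function $\sfc$ on $\bR$ such that
\[
a=U^+a^+=U^-a^-,\qquad\int(a\circ g^{\Lambda s})\,V_{r'}\,d\xi=\delta_{rr'}\,\sfc(s),\qquad|\sfc(s)|\le Ce^{-2\Lambda|s|}.
\]
If $\Gamma$ is continuous, $|\Gamma(s)|\le Ce^{\Lambda|s|}$ and $\sfc*\Gamma=0$, then $\Gamma=0$.
\end{lem}

\begin{prop}\label{prop:identity}
For every admissible $\psi$ and every $r$, with $Z_i$ as in \eqref{eq:Z},
\[
\av{\nabla K_r(p_i)\cdot Z_i\psi_i}\longrightarrow0 .
\]
\end{prop}
\begin{proof}
Put $\Gamma_L(s)=\av{\nabla K_r(p_i)\cdot Z_i\psi_{i,s}}$. By \eqref{eq:growth}, $|\Gamma_L(s)|\le Ce^{\Lambda_0|s|}$. Since $\partial_s\psi_{i,s}=(\cA\psi_i)\circ S^s$, the derivatives $\Gamma_L'$ are bounded on compact sets, uniformly in $L$. It is therefore enough to show that every locally uniform limit point $\Gamma$ vanishes.

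Fix $s_0$, set $a_s=a\circ g^{\Lambda(s-s_0)}$, and let $I(s)=\av{a_s(\xi_i)\tilde\psi_{i,s}}$. For $t\ge0$ we have
\[
a\circ g^{\pm t}=e^{-t}\,U^\pm(a^\pm\circ g^{\pm t}),\qquad\|a^\pm\circ g^{\pm t}\|_\pm\le C .
\]
Hence Proposition \ref{prop:key} and \eqref{eq:growth} give, for $R>|s_0|$,
\begin{equation}\label{eq:ends}
|I(\pm R)|\le C_{s_0}\,\ve\,e^{-(\Lambda-\Lambda_0)R}+C_{s_0,R}\,L^{-1/2}.
\end{equation}
On the other hand $\partial_s(a_s\tilde\psi_{i,s})=\cX_0(a_s\tilde\psi_{i,s})$. So \eqref{eq:stationary} gives
\[
I'(s)=-\ve\av{\cX_1(a_s(\xi_i)\tilde\psi_{i,s})}+O(1/L),
\]
locally uniformly in $s$. Integrate and divide by $\ve$. Because $L^{-1/2}/\ve\to0$,
\begin{equation}\label{eq:solvability}
\limsup_{L\to\infty}\Big|\int_{-R}^R\av{\cX_1(a_s(\xi_i)\tilde\psi_{i,s})}\,ds\Big|\le C_{s_0}e^{-(\Lambda-\Lambda_0)R}.
\end{equation}

By \eqref{eq:X1}, the function $\cX_1(a_s(\xi_i)\tilde\psi_{i,s})$ is a finite sum of terms $f(\xi_i)\Psi_i$, with $\Psi_i$ independent of $\xi_i$ and $\|\Psi\|$ bounded. By Corollary \ref{cor:haar} we may replace each $f$ by its mean, at a cost $o(1)$. The term $a_s(\xi_i)\sum_{j\ne i}\cX_{1,j}\tilde\psi_{i,s}$ then disappears, since $a$ has zero mean.

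For $j=i$ only the component $V_r$ contributes. Write $\sfc$ and $\sfc'$ for the values of these functions at $s-s_0$. Integration by parts on $\Sigma$ and \eqref{eq:sl2} give $\int V_ra_s=\sfc$ and
\[
\Lambda\!\int V_r\,Xa_s=-\Lambda\!\int a_s\,XV_r=\Lambda\!\int\big[(U^-V_r)U^+a_s-(U^+V_r)U^-a_s\big]=\sfc' .
\]
Consequently the mean over $\xi_i$ of $\cX_{1,i}(a_s\tilde\psi_{i,s})$ is
\[
\sfc\,\nabla K_r\cdot\partial_i\psi_{i,s}+\sfc'\,K_r\big[(\phi'+\phi/E_i)\tilde\psi_{i,s}+\phi\,\partial_{E_i}\tilde\psi_{i,s}\big]
=\sfc\,\nabla K_r\cdot\partial_i\psi_{i,s}+\sfc'\,K_rD_i\psi_{i,s}.
\]

Let $I_1(s)=\av{K_r(p_i)D_i\psi_{i,s}}$, so that $|I_1(s)|\le Ce^{\Lambda_0|s|}$. The operator $D_i$ commutes with $\cA$. Also $\av{\cA(K_rD_i\psi_{i,s})}=O(\ve+1/L)$ by \eqref{eq:stationary}. Thus
\[
I_1'(s)=\av{K_r\,\cA D_i\psi_{i,s}}=\av{\nabla K_r\cdot\partial_i\Phi\;D_i\psi_{i,s}}+o(1).
\]
After an integration by parts in $s$, the integral in \eqref{eq:solvability} becomes
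\[
\int_{-R}^R\sfc(s-s_0)\Gamma_L(s)\,ds+\big[\sfc(s-s_0)I_1(s)\big]_{-R}^R+o(1).
\]
Let $L\to\infty$ and then $R\to\infty$. We obtain $(\sfc*\Gamma)(s_0)=0$. As $s_0$ is arbitrary, Lemma \ref{lem:kernel} gives $\Gamma=0$.
\end{proof}

\section{The limit state: structure}\label{sec:structure}
From now on we discard the variables $\xi_i$. Thus $x=(q,p,E)$, $dx=dq\,dp\,E\,dE$, and $\omega$ is a locally finite configuration in $\bR^d$. Let $\mu_L$ be the law of the periodically extended configuration, seen from a uniform point of $\bT_L$ at a uniform time in $[0,Lt_*]$. We write $N_\Delta$ for the number of molecules in $\Delta$.

\begin{lem}\label{lem:compact}
Along a subsequence, $\mu_L$ converges on all bounded local measurable functions to a translation invariant law $\mu$. This law has finite energy density and is locally absolutely continuous with respect to $\Pi$. For bounded $\Delta$, the variable $N_\Delta$ is uniformly integrable under the $\mu_L$.
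\end{lem}
\begin{proof}
Relative entropy is convex, and it is superadditive over disjoint cubes when the reference law is $\Pi$. So by \eqref{eq:apriori} the marginal of $\mu_L$ in a cube $\Delta$ has relative entropy at most $C|\Delta|$. The local densities are therefore uniformly integrable, and a diagonal argument gives $\mu$. Under $\Pi$ the variable $N_\Delta$ has all exponential moments, which gives the last claim. The energy bound passes to the limit by truncation.
\end{proof}

The functions used below are not local, but they depend on distant molecules only through $\rho$ and sums like it with exponentially decaying weights. Deleting the molecules outside a large ball changes these sums by an amount whose mean is small, uniformly in $L$. So convergence extends to such functions when they are bounded by $C(1+N_\Delta)$.

Let $\rho_\omega$ be the function $\rho$ of the configuration $\omega$. The energy needed to add a molecule at $q$ is
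\[
I(q,\omega)=J\int e^{-\rho_\omega(y)}\big(1-e^{-\chi(y-q)}\big)\,dy\in[0,C].
\]
We have $\partial_i\Phi=\nabla_qI(q_i,\omega\setminus x_i)$. The reduced Campbell measure $\cC$ of a law $\nu$ is defined by $\int f\,d\cC=\nu(\sum_if(x_i,\omega\setminus x_i))$. A translation invariant law $\nu$ of finite intensity is a \emph{Gibbs state} with parameter $\lambda\in\cD$ if
\begin{equation}\label{eq:GNZ}
\cC(dx,d\omega)=e^{\lambda\cdot(1,\,p,\,\kappa(p)+E+I(q,\omega))}\,dx\,\nu(d\omega).
\end{equation}
By \cite{NZ}, an equation of this form is equivalent to the corresponding Dobrushin--Lanford--Ruelle equations.

\begin{prop}\label{prop:gibbs}
Almost every ergodic component of $\mu$ under translations is either the vacuum or a Gibbs state.
\end{prop}
\begin{proof}
As in \cite{FFL,LO}, we first extract what the energy exchanges give, and use stationarity at the end.

\smallskip\noindent{\em Step 1: one tagged molecule.}
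Let $f,f_0\in\cC_c^\infty(\bR^d\times\bR^d\times(0,\infty))$ with $f_0\ge0$, and let $Q(\omega)=\exp(-\rho_\omega(0)-\sum_jf_0(x_j))$. Define $\psi_i$ as the integral over $y\in\bT_L$ of $f(x_i)Q(\omega\setminus x_i)$, with all positions measured from $y$ and the periodic images of $x_i$ omitted. Each differentiation in the variables of the other molecules costs at most a factor $C(1+\rho)$, which is absorbed by $e^{-\rho}$. So $\psi$ is admissible.

Let $Z=\nabla_q-\nabla_qI(q,\omega)\,D$. Proposition \ref{prop:identity} gives, for the Campbell measure of $\mu$,
\[
\int(\nabla K_r\cdot Zf)\,Q\,d\cC=0 .
\]
Laplace functionals determine finite signed measures on configurations, and $e^{-\rho_\omega(0)}>0$. Hence $Q$ can be replaced by any bounded measurable function. Since $Z$ does not differentiate in $p$, the dependence on $p$ may be measurable too. By Lemma \ref{lem:compact}, $\nabla K(p)$ is invertible $\cC$-almost everywhere. We conclude that
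\begin{equation}\label{eq:Znull}
\int Zf(q,E)\;Q(p,\omega)\,d\cC=0
\end{equation}
for all $f\in\cC_c^\infty(\bR^d\times(0,\infty))$ and all bounded measurable $Q$.

By the ergodic theorem, a translation invariant function agrees almost surely with a tail measurable one, and the latter is unaffected by the removal of a point. Thus \eqref{eq:Znull} holds for almost every ergodic component. Fix such a component $\nu$, of density $n\in(0,\infty)$. In Steps 2 and 3, $\cC$ is its Campbell measure. We write $\langle\cdot\rangle$ for the mean over the law of the mark $(p,E)$ of a typical molecule.

\smallskip\noindent{\em Step 2: two tagged molecules.}
Let $\cC_2(dx,dx',d\omega)$ be the reduced Campbell measure of pairs of distinct molecules. Restrict it to $q,q'$ in an open ball $\bB$ and to $N_\bB(\omega)\le m$. It is then finite, and we disintegrate it with respect to $(p,p',\omega)$. Let $\varsigma$ be a typical conditional measure, in the variables $(q,E,q',E')$.

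Apply \eqref{eq:Znull} with $Q$ a sum over the second molecule, and use the symmetry of $\cC_2$. This gives $\varsigma(Z_kf)=\varsigma(Z_k'f)=0$ for all $f\in\cC^\infty_c$, where
\[
Z_k=\partial_{q_k}-(\partial_{q_k}I_2)D,\qquad Z_k'=\partial_{q_k'}-(\partial_{q_k'}I_2)D',
\]
and $I_2=J\int e^{-\rho_\omega(y)}(1-e^{-\chi(y-q)-\chi(y-q')})\,dy$. Now $\sum_k[Z_k,Z_k']=b\,(D-D')$ with
\[
b(q,q')=-J\int e^{-\rho_\omega(y)-\chi(y-q)-\chi(y-q')}\,\nabla\chi(y-q)\cdot\nabla\chi(y-q')\,dy .
\]
The function $b$ is real analytic on $\bR^{2d}$ and negative on the diagonal.

Consider the distribution $T(f)=\varsigma((D-D')f)$. The commutator identity gives $bT=0$. Since $D-D'$ commutes with $Z_k$ and $Z_k'$, we also have $T(Z_kf)=T(Z_k'f)=0$. If a smooth function $b_1(q,q')$ satisfies $b_1T=0$, then so do its first derivatives, because $(\partial_{q_k}b_1)f=Z_k(b_1f)-b_1Z_kf$, and similarly for $q'$. Thus every derivative of $b$ annihilates $T$. By analyticity, at each point some derivative of $b$ is nonzero. Therefore $T=0$.

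Take $f\in\cC_c^\infty(\bR^d\times(0,\infty))$ and $f_1\in\cC^\infty_c(0,\infty)$ with $\langle f_1\rangle\neq0$. Let $Q(p,\omega)$ be bounded and depend on $\omega$ only in a ball $\bB_0$, and let $\bB_R$ be the centered ball of large radius $R$. The identity $T=0$ gives
\[
\int\big[(Df)f_1(E')-f\,(Df_1)(E')\big]\,Q\;1_{\{q'\in\bB_R\setminus\bB_0\}}\,1_{\{N_{\bB_R}(\omega)\le2n|\bB_R|\}}\,d\cC_2=0 .
\]
Write this as the $\cC$-integral of a sum over $x'$, divide by $|\bB_R|$ and let $R\to\infty$. The last indicator keeps the averages bounded. By the ergodic theorem,
\begin{equation}\label{eq:Dnull}
\int(Df-\beta f)\,Q\,d\cC=0,\qquad\beta:=\langle Df_1\rangle/\langle f_1\rangle .
\end{equation}
This extends to all bounded measurable $Q$.

\smallskip\noindent{\em Step 3: the Gibbs property of positions and internal energies.}
By \eqref{eq:Znull} and \eqref{eq:Dnull}, the conditional measures of $\cC$ given $(p,\omega)$ annihilate the ranges of $D-\beta$ and of $\nabla_q-\beta\nabla_qI$. Solving these equations,
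\[
\cC(dx,d\omega)=e^{-\beta(E+I(q,\omega))}\,dq\,E\,dE\;\tilde\cC(dp,d\omega)
\]
for some measure $\tilde\cC$. Finiteness of the intensity forces $\beta>0$.

Let $f(p)$ and $Q(\omega)$ be bounded, with $Q$ depending only on $\bB_0$. Integrating $e^{\beta I}fQ$ over $q\in\bB_R\setminus\bB_0$, we get
\[
\beta^{-2}\,|\bB_R\setminus\bB_0|\int fQ\,d\tilde\cC=\nu\Big(Q\sum_{q_i\in\bB_R\setminus\bB_0}f(p_i)\,e^{\beta I(q_i,\omega\setminus x_i)}\Big).
\]
The $L^1$ ergodic theorem shows that $\tilde\cC=\gamma(dp)\,\nu(d\omega)$ for a finite measure $\gamma$. This is \eqref{eq:GNZ}, except that the momentum distribution is still arbitrary. In particular, given the positions, all the $p_i$ and $E_i$ are independent, the marks have a common law, and $\beta=2/\langle E\rangle$.

\smallskip\noindent{\em Step 4: the momenta.}
Let $\mathsf M$ be the mean per unit volume of $\sum_i\partial_i\Phi\otimes\partial_i\Phi$ under $\nu$. We claim that it is positive definite. Otherwise $I(\cdot,\omega)$ is almost surely constant along some fixed direction. By Step 3 the same holds for $I(\cdot,\omega\cup x')$, for almost all $x'$. But the difference of these two functions is strictly negative and vanishes at infinity, a contradiction.

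The averages $\nu(e^{-\beta I(q,\cdot)})$ and $\nu(\nabla_qI\,e^{-\beta I(q,\cdot)})$ do not depend on $q$. Differentiating them and using Step 3, we find that $\sum_i\partial_i\Phi$ has mean zero and that $\sum_i\partial_i\partial_i\Phi$ has mean $\beta\mathsf M$ per unit volume.

Choose $\vartheta\in\cC_c^\infty(\bR^d)$ with $\vartheta\ge0$ and $\int\vartheta=1$. For $f\in\cC_c^\infty(\bR^d)$, and for $f_1,\dots,f_m$ smooth functions of $(p,E)$ that are compactly supported or constant, put
\[
\bar f_k=R^{-d}\sum_i\vartheta(q_i/R)f_k(p_i,E_i),\qquad\bar\psi=R^{-d}\sum_i\vartheta(q_i/R)f(p_i)\,(\partial_i\Phi)_l .
\]
As $R\to\infty$, the ergodic theorem and the independence of the marks give, in the component $\nu$,
\[
\bar f_k\to n\langle f_k\rangle,\qquad\cA\bar f_k\to0,\qquad\bar\psi\to0,\qquad\cA\bar\psi\to-(\mathsf M\,\mathsf d_f)_l,
\]
where $\mathsf d_f=\langle\nabla f\rangle-\beta\langle(v-u)f\rangle$ and $u=\langle v\rangle$. For the last limit we used $\sum_j\partial_j\partial_i\Phi=0$ to replace $v_j$ by $v_j-u$, after which only $j=i$ contributes. These limits also hold in $L^1(\mu)$, with the value zero on the vacuum.

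Let $\Psi=\Psi_0(\bar f_1,\dots,\bar f_m)\sin\bar\psi$, with $\Psi_0$ smooth and compactly supported. As in \eqref{eq:stationary}, $\mu_L(\cA\Psi)=O(\ve+1/L)$. Hence $\mu(\cA\Psi)=0$, and $R\to\infty$ gives
\[
\mu\big(\Psi_0(n\langle f_1\rangle,\dots,n\langle f_m\rangle)\,\mathsf M\,\mathsf d_f\big)=0 .
\]
The vector $\mathsf d_f$ is measurable with respect to the $\sigma$-field generated by $n$ and the law of the marks. On $\{n>0\}$, the conditional expectation of $\mathsf M$ given this $\sigma$-field is positive definite. So $\mathsf d_f=0$ almost surely, for a countable dense set of $f$. This means that $\gamma$ has a density proportional to $e^{-\beta(\kappa(p)-u\cdot p)}$. Since $|u|=|\langle v\rangle|<1$, equation \eqref{eq:GNZ} holds with $\lambda\in\cD$.
\end{proof}

\section{The limit state: currents and entropy production}\label{sec:currents}
Define the bounded quantities
\[
\tau_i^{kl}=J\int_{\bR^d}e^{-\rho(y)}(q_i-y)_k\,\partial_l\chi(y-q_i)\,dy,\qquad\tau_i^k=(\tau_i^{kl})_l,
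\]
and the currents
\[
\sfj_k=\sum_i\Big(v_{ik},\;v_{ik}p_i+\tau_i^k,\;v_{ik}(\kappa_i+E_i)+\tau_i^k\cdot v_i\Big)\delta_{q_i}-(0,\mathbf e_k,0)\,J(1-e^{-\rho(y)})\,dy .
\]
Let $\eta^\ve$ be $\eta$ with $\ve W(x_i)$ added to the energy of each molecule.

\begin{lem}\label{lem:balance}
For $f\in\cC^2(\bT,\bR^{d+2})$,
\[
\Big|L\,\cX\langle f,\eta^\ve\rangle-\sum_k\langle\partial_kf,\sfj_k\rangle\Big|\le C\|f\|_{\cC^2}\,(\ve+1/L)\,L^{-d}\sum_i(\kappa_i+E_i).
\]
\end{lem}
\begin{proof}
We have $\dot q_i=v_i+O(\ve)$ and $\dot p_i=J\int e^{-\rho}\nabla\chi(y-q_i)dy$. The derivative of $\kappa_i+E_i+\ve W(x_i)$ is $\dot q_i\cdot\dot p_i$. For a scalar function $f_L=f(\cdot/L)$,
\begin{align*}
\sum_if_L(q_i)\dot p_i&=J\sum_i\int\big(f_L(q_i)-f_L(y)\big)e^{-\rho}\,\nabla\chi(y-q_i)\,dy-J\int_{\bT_L}\nabla f_L\,(1-e^{-\rho}),\\
\sum_if_L(q_i)\,\dot q_i\cdot\dot p_i&+\frac d{dt}\,J\!\int_{\bT_L}f_L(1-e^{-\rho})=J\sum_i\int\big(f_L(q_i)-f_L(y)\big)e^{-\rho}\,\dot q_i\cdot\nabla\chi(y-q_i)\,dy .
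\end{align*}
Expand $f_L(q_i)-f_L(y)$ to first order at $q_i$, and add the convective terms.
\end{proof}

Put $\bar\sfj_k(y)=\ell^{-d}\sfj_k(y+[0,\ell)^d)$. Because the velocities are bounded,
\begin{equation}\label{eq:linear}
|\bar\sfj_k|\le C(1+|\bar\eta|).
\end{equation}
By Lemma \ref{lem:thermo}, the $\ff_k$ are smooth functions of $w$ on the open set $\nabla\Theta(\cO)$. Let $\Upsilon\ge0$ be continuous, with compact support in this set, and equal to one near the range of the solution. Define
\[
\Xi_\ell(y)=\Upsilon(\bar\eta(y))\sum_k\big|\bar\sfj_k(y)-\ff_k(\bar\eta(y))\big| .
\]

\begin{lem}\label{lem:oneblock}
Along the subsequence of Lemma \ref{lem:compact}, $\lim_{\ell\to\infty}\lim_{L\to\infty}\mu_L(\Xi_\ell(0))=0$.
\end{lem}
\begin{proof}
By \eqref{eq:linear}, $\Xi_\ell$ is bounded uniformly in $\ell$. So the inner limit is $\mu(\Xi_\ell(0))$, and it suffices to show that $\Xi_\ell(0)\to0$ in probability in each ergodic component $\nu$. This is clear for the vacuum.

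Let $\nu$ be a Gibbs state with parameter $\lambda$. By the ergodic theorem and \eqref{eq:boundary}, $\bar\eta$ and $\bar\sfj_k$ converge to the mean densities of $\eta$ and $\sfj_k$. Call the first one $w=(n,\varpi,e)$. We may assume $w\in\nabla\Theta(\cO)$. Then $\lambda\in\cO$ and $w=\nabla\Theta(\lambda)$, by Lemmas \ref{lem:thermo} and \ref{lem:virial}.

Integration by parts in the momentum distribution gives
\[
\langle v\rangle=u,\qquad\langle v_kp\rangle=u_k\langle p\rangle+\mathbf e_k/\beta,\qquad\langle v_k\kappa\rangle=u_k\langle\kappa\rangle+u_k/\beta .
\]
Let $\fe$ be the potential energy density. By Lemma \ref{lem:virial}, the mean of $\sum_i\tau_i^k$ per unit volume is $(\fe+P-n/\beta)\mathbf e_k$. The marks are independent of the positions. Hence the mean density of $\sfj_k$ is $(nu_k,\;u_k\varpi+P\mathbf e_k,\;u_k(e+P))=\ff_k(w)$.
\end{proof}

What remains is the computation of \cite{Ya,OVY}.

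\begin{prop}\label{prop:gronwall}
Along the same subsequence, $\limsup\sup_{t\le t_*}h_L(t)\le0$.
\end{prop}
\begin{proof}
The last expression in \eqref{eq:euler} shows that $\nabla_w\ff_k=\nabla^2(u_k\Theta)\,(\nabla^2\Theta)^{-1}$. Therefore
\[
\partial_t\lambda=-\sum_k(\nabla_w\ff_k)^T\partial_k\lambda,\qquad\sum_k\int_\bT\partial_k\lambda\cdot\ff_k(w)\,dy=\int_\bT\Div(u\Theta)\,dy=0 .
\]
The entropy $\Ent(\bP_t)$ is constant. We apply Lemma \ref{lem:balance}, then \eqref{eq:replace} and its analogue for the currents, and obtain
\[
h_L(t)=h_L(0)-\sum_k\int_0^t\bE_{Ls}\Big[L^{-d}\!\int\partial_k\lambda(s,y/L)\cdot\mathcal R_k\,dy\Big]ds+O(\ve+\ell/L+1/\ell).
\]
Here $\mathcal R_k=\bar\sfj_k-\ff_k(w)-\nabla_w\ff_k(w)(\bar\eta-w)$, with $w=w(s,y/L)$.

We claim that $|\mathcal R_k|\le\Xi_\ell(y)+C\varrho(\bar\eta-w)$. When $|\bar\eta-w|$ is below a fixed small constant, this is Taylor's formula. Otherwise it follows from \eqref{eq:linear}. By Lemmas \ref{lem:control} and \ref{lem:oneblock}, for every $\delta>0$ we can choose $\ell$ so that, for large $L$ and all $t\le t_*$,
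\[
h_L(t)\le\delta+C\int_0^th_L(s)\,ds .
\]
The constant $C$ does not depend on $\delta$, and Gronwall's inequality concludes the proof.
\end{proof}

\section{Weaker couplings: frozen internal energies}\label{sec:weak}
We prove part (b) of Theorem \ref{thm:main}. Let $L\ve^2\to0$ and $f\in\cC^\infty_c(0,\infty)$. By \eqref{eq:X1},
\[
\cX f(E_i)=-\ve\Lambda\,\phi(E_i)f'(E_i)\,(XV)(\xi_i)\cdot K(p_i).
\]
The function $XV$ has zero mean, and Corollary \ref{cor:haar} does not require a lower bound on $\ve$. Hence
\begin{equation}\label{eq:frozen}
L^{-d}\Big|\bE_{Lt_*}\sum_if(E_i)-\bE_0\sum_if(E_i)\Big|\le CL\ve\big(\ve+L^{-1/2}\big)\longrightarrow0 .
\end{equation}

If (b) fails, then by Corollary \ref{cor:fields} we have $h_L(t)\to0$ along a subsequence, both for $t=0$ and for $t=t_*$. Let $\hat f(\beta)=\beta^2\int f(E)e^{-\beta E}E\,dE$. Under the local Gibbs state $\bP^*$ the $E_i$ are independent given the positions. So for every real $\theta$,
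\[
\bE^*\exp\Big(\theta\sum_i\big[f(E_i)-\hat f(\beta(t,q_i/L))\big]-C\theta^2N\Big)\le1 .
\]
By Lemma \ref{lem:localGibbs}, the entropy inequality with small $\pm\theta$, and Corollary \ref{cor:fields},
\[
L^{-d}\,\bE_{Lt}\sum_if(E_i)\longrightarrow\int_\bT n(t,y)\,\hat f(\beta(t,y))\,dy\qquad(t=0,\,t_*).
\]
The two limits agree by \eqref{eq:frozen}, for every $f$. By uniqueness of Laplace transforms, the image of $n\,dy$ under $\beta$ is the same at both times. Since $n>0$, the temperature is uniform at time $t_*$, contrary to the assumption. \qed

\appendix
\section{Equilibrium thermodynamics}\label{app:thermo}
The facts collected here are of a standard type. We include the proofs because our interaction has infinite range and is not a pair potential.

Let $z(\lambda)=\int e^{\lambda\cdot(1,p,\kappa+E)}dp\,E\,dE$. Adding a molecule never lowers the potential energy. Therefore $1\le\cZ_\Delta\le e^{z|\Delta|}$, and every Gibbs measure considered here, in finite or infinite volume, has spatial intensity at most $z$.

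\begin{lem}\label{lem:thermo}
Along the dilates of any parallelepiped, $|\Delta|^{-1}\log\cZ_\Delta$ converges to a convex function $\Theta$ that does not depend on the shape, and $\log\cZ_\Delta\ge|\Delta|\Theta$. If $\lambda'\in\cO$ and $\nabla\Theta(\lambda')$ is a subgradient of $\Theta$ at $\lambda\in\cD$, then $\lambda=\lambda'$. In particular $\nabla\Theta$ is a diffeomorphism of $\cO$ onto an open set. For given $\beta$ and $u$, we have $\lambda\in\cO$ when $z(\lambda)$ is small enough.
\end{lem}
\begin{proof}
For disjoint sets $\Phi_{\Delta\cup\Delta'}\ge\Phi_\Delta+\Phi_{\Delta'}$. So $\log\cZ_\Delta$ is subadditive, translation invariant and of order $|\Delta|$. Tiling a large parallelepiped by translates of any fixed one proves the first statement.

If two points share a subgradient, $\Theta$ is affine on the segment joining them. This is impossible when one of them lies in $\cO$, which proves the second statement.

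For the last one, expand the exponential:
\[
e^{-\beta\Phi_\Delta}=e^{-\beta J|\Delta|}\sum_{m\ge0}\frac{(\beta J)^m}{m!}\int_{\Delta^m}\prod_{k,i}e^{-\chi(y_k-q_i)}\,dy .
\]
Thus $e^{\beta J|\Delta|}\cZ_\Delta$ is the partition function of two species, with activities $z$ and $\beta J$, and with the pair potential $\chi\ge0$ between unlike particles.

We use \cite[Theorem 1]{Ue}. For a nonnegative pair potential $\mathsf u$ and a complex activity measure $\mathsf z$, it states that if $\int(1-e^{-\mathsf u(x,x')})e^{\mathsf a(x')}|\mathsf z|(dx')\le\mathsf a(x)$ for some $\mathsf a\ge0$, then the cluster expansion of the logarithm of the partition function converges and is bounded by $\int e^{\mathsf a}\,d|\mathsf z|$.

Let $c_0=\int(1-e^{-\chi})$. Take $\mathsf a=e|\beta|Jc_0$ on the first species and $\mathsf a=1$ on the second. The condition holds when $|z|c_0\exp(e|\beta|Jc_0)\le1$. By Vitali's theorem $\Theta$ is analytic in $(z,\beta)$ in the interior of this region, and $\Theta=ze^{-\beta Jc_0}+O(z^2)$, with the same estimate for derivatives in $\lambda$. The Hessian in $\lambda$ of the first term is $ze^{-\beta Jc_0}$ times the matrix of second moments of $(1,p,\kappa+E+Jc_0)$. This matrix is positive definite.
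\end{proof}

\begin{lem}\label{lem:virial}
Let $\nu$ be a Gibbs state with parameter $\lambda\in\cD$. Let $w=(n,\varpi,e)$ be the mean density of $\eta$, and $\fe=J\nu(1-e^{-\rho(0)})$. Then $w$ is a subgradient of $\Theta$ at $\lambda$, and the mean per unit volume of $\sum_i\tau_i^{kl}$ is
\[
t^{kl}=\delta_{kl}\big(\fe+(\Theta(\lambda)-n)/\beta\big).
\]
\end{lem}
\begin{proof}
Let $\Delta$ be a cube of side $\ell$, let $\nu_\Delta$ be the marginal of $\nu$ in $\Delta$, and let $\gamma_\Delta=e^{\lambda\cdot\eta_\Delta}d\omega/\cZ_\Delta$. Given the configuration $\omega'$ outside $\Delta$, the law inside is $\gamma'_\Delta\propto e^{-\beta R}\gamma_\Delta$, where
\[
R=J\int e^{-\rho_{\omega'}}(1-e^{-\rho_\omega})-\Phi_\Delta,\qquad|R|\le J\int_{\Delta^c}\rho_\omega+J\int_\Delta\rho_{\omega'} .
\]
By Jensen's inequality, $\Ent(\gamma'_\Delta|\gamma_\Delta)\le\beta\gamma_\Delta(R)-\beta\gamma'_\Delta(R)$. Convexity and the bound on the intensities give $\Ent(\nu_\Delta|\gamma_\Delta)\le C\ell^{d-1}$. With \eqref{eq:boundary}, this shows that
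\[
\ell^{-d}\Ent(\nu_\Delta)\longrightarrow\lambda\cdot w-\Theta(\lambda).
\]
By \eqref{eq:gibbs} this limit is at least $\lambda'\cdot w-\Theta(\lambda')$ for every $\lambda'\in\cD$. So $w$ is a subgradient.

Next move every molecule from $q_i$ to $Aq_i$, where $A$ is a matrix close to the identity. The deformed law in $A\Delta$ has entropy $\Ent(\nu_\Delta)-n\ell^d\log\det A$. Its mean potential energy is $\ell^d\fe_A+o(\ell^d)$, with
\[
\fe_A=\det A\;J\,\nu\Big(1-e^{-\sum_i\chi(-Aq_i)}\Big).
\]
Applying \eqref{eq:gibbs} in $A\Delta$ and letting $\ell\to\infty$, we get
\[
(\det A-1)\Theta(\lambda)-n\log\det A+\beta(\fe_A-\fe)\ge0,
\]
with equality at the identity. So the derivative in any direction $B$ vanishes there. By translation invariance $t^{kl}=J\nu(e^{-\rho(0)}\sum_iq_{ik}\partial_l\chi(-q_i))$. Hence this derivative is $(\Theta-n+\beta\fe)\operatorname{tr}B-\beta\sum_{k,l}B_{lk}t^{kl}$, and the formula follows.
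\end{proof}

\section{The properties of $\sfc$}\label{app:kernel}
\begin{proof}[{\bf Proof of Lemma \ref{lem:kernel}}]
Write the eigenvalue of $V_r$ as $-\sigma(1-\sigma)<0$, so that $0<\operatorname{Re}\sigma<1$. The Casimir operator
\[
X^2+X-2U^+U^-=X^2-X-2U^-U^+
\]
commutes with $X$ and $U^\pm$, and it acts on functions on $M$ as the Laplacian. Put $Q_\pm=X^2\pm X+\sigma(1-\sigma)$. On any polynomial in $X$ applied to $V_r$ we then have $Q_+=2U^+U^-$ and $Q_-=2U^-U^+$. Define the real function
\[
a=Q_+Q_-V_r=(\sigma^2-X^2)\big((1-\sigma)^2-X^2\big)V_r .
\]
It equals $U^+a^+$ and $U^-a^-$, with $a^+=2U^-Q_-V_r$ and $a^-=2U^+Q_+V_r$.

By the mean value theorem for eigenfunctions \cite[Introduction, \S4]{He}, the average of $V_r$ over a hyperbolic circle of radius $|t|$ is its value at the center times
\[
\mathsf P(t)=\frac1\pi\int_0^\pi(\cosh t+\sinh t\cos\vartheta)^{-\sigma}d\vartheta=\frac1\pi\big(\sech^\sigma*\sech^{1-\sigma}\big)(t).
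\]
The second form comes from the substitution $\cos\vartheta=-\tanh x$. Hence $\int(V_r\circ g^t)V_{r'}\,d\xi=\delta_{rr'}\mathsf P(t)$. Now use the identity
\begin{equation}\label{eq:sech}
(m^2-\partial_t^2)\sech^m=m(m+1)\sech^{m+2}.
\end{equation}
It shows that $\sfc(s)$ is a nonzero constant times $(\sech^{\sigma+2}*\sech^{3-\sigma})(\Lambda s)$. Both exponents have real part greater than $2$, which gives the decay of $\sfc$.

For the last assertion, rescale the variable by $\Lambda$. Suppose that $\operatorname{Re}m>2$ and $\sech^m*\,\Gamma=0$, with $\Gamma$ continuous and $O(e^{|t|})$. By \eqref{eq:sech} and induction, $\sech^{m+2k}*\,\Gamma=0$ for all $k\ge0$. As $k\to\infty$, the kernels $\sech^{m+2k}/\int\sech^{2k}$ form an approximate identity whose tails are negligible against $e^{|t|}$. Hence $\Gamma=0$. Convolution with $\sech^m$ preserves continuity and the growth condition, so we may apply this argument to the two factors of $\sfc$ in turn.
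\end{proof}

\end{document}
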